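# Shadows of the Birkhoff and perfect matching polytopes are subexponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar projection of the perfect matching polytope of an $n$-vertex graph has at most $n^{O(\sqrt n)}$ vertices. In particular, the parametric assignment problem has subexponentially many breakpoints. The best previous upper bound, even for the Birkhoff polytope, was $2^{O(n)}$. We also prove subexponential bounds for projections of dimension $o(n/\log^3 n)$ and for matroid intersection polytopes.

## 1. Introduction

For a polytope $P$, let $\sigma_d(P)$ be the largest number of vertices of a linear image of $P$ in $\mathbb R^d$. The number $\sigma_2(P)$ is the *shadow complexity* of $P$. Up to a constant factor, it is the largest number of linear pieces of a function $\lambda\mapsto\min_{x\in P}\langle a+\lambda b,x\rangle$.

Let $B_n$ be the Birkhoff polytope of $n\times n$ doubly stochastic matrices. For even $n$, let $\mathrm{PM}_n$ be the perfect matching polytope of $K_n$. The perfect matching polytope of any $n$-vertex graph is a face of $\mathrm{PM}_n$. In particular, $B_n$ is a face of $\mathrm{PM}_{2n}$.

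### Previous results

Hrubeš and Yehudayoff [HY] posed the problem of determining $\sigma_2(B_n)$ and gave the bounds
$$n^{\Omega(\log n)}\le\sigma_2(B_n)\le 2^{O(n)}.$$
The lower bound comes from Carstensen's construction for parametric shortest paths [C1]; see also [MS, GR]. For shortest paths it is tight, by a result of Gusfield [Gu]. Parametric minimum cut, in contrast, can have exponentially many breakpoints [C2].

Polynomial bounds for assignments are known for special weights, most recently those arising from planar rotations [BCS]. To our knowledge, the general upper bound has not been improved, and it was open whether $\sigma_2(B_n)$ is exponential.

A conditional answer was available. Depth reduction [Tv] writes the determinant as a sum of $n^{O(\sqrt n)}$ products of $O(\sqrt n)$ polynomials, each with $n^{O(\sqrt n)}$ monomials. The $\tau$-conjecture for Newton polygons [KPTT] therefore implies $\sigma_2(B_n)\le n^{O(\sqrt n)}$. We prove this bound unconditionally, and for all graphs.

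### New results

**Theorem 1.** $\sigma_2(\mathrm{PM}_n)\le n^{O(\sqrt n)}$. Consequently $\sigma_2(B_n)\le n^{O(\sqrt n)}$.

**Theorem 2.** For all $d\ge1$, $\sigma_d(\mathrm{PM}_n)\le\exp\big(O(\sqrt{dn}\,\log^{3/2}n)\big)$.

**Theorem 3.** If $P$ is the convex hull of the common bases of two matroids of rank $r\ge2$ on $m$ elements, then $\sigma_2(P)\le m^{O(\sqrt{r\log r})}$.

All implied constants are absolute, and the projections may have arbitrary real coefficients.

Theorem 1 settles whether $\sigma_2(B_n)$ is exponential. It does not determine the exact growth rate: the gap between $n^{\Omega(\log n)}$ and $n^{O(\sqrt n)}$ remains.

Theorem 2 gives $2^{o(n)}$ whenever $d=o(n/\log^3 n)$. This range is optimal up to the logarithmic factor, because $d$ disjoint 4-cycles give $\sigma_d(\mathrm{PM}_n)\ge2^d$ for $d\le n/4$.

### Method

Akian, Bapat and Gaubert [ABG] show that the generic valuations of the eigenvalues of a matrix polynomial are the breakpoints of a parametric assignment problem. They analyse each breakpoint by rescaling, keeping only leading-order terms, and restricting to the subgraph of saturated edges. That subgraph defines a face of $B_n$.

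Our proof also passes from leading-order data to a face, repeatedly and for a whole class of weight vectors at once. Suppose the directions of the current face are generated by short integer vectors. Then a fixed list of comparisons determines the rescaled weights on that face to leading order, and so identifies a smaller face containing the optimum. If the directions are not so generated, we show that the face is covered by a few products of smaller matching polytopes.

Several ideas are borrowed:

- Approximate weights identify a tight constraint, as in Tardos [Ta].
- Faces are studied through short cycles, as in [FGT, GT].
- Small tight odd sets are contracted to weighted nodes, as in [ST].
- Separators are found by region growing [LR].
- Planar shadows are bounded through unions and Minkowski sums, as in [Gu, HY].

## 2. A general counting principle

Fix a set $E$ with $m=|E|\ge2$. We identify subsets of $E$ with their indicator vectors and write $w(x)=\langle w,x\rangle$. For a polytope $F\subset\mathbb R^E$, let $\operatorname{vert}F$ be its vertex set and $\operatorname{lin}F$ the span of $F-F$.

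A family $\mathcal P$ of nonempty $0/1$ polytopes in $\mathbb R^E$ is *admissible* if it is closed under taking nonempty faces and every $F\in\mathcal P$ has the following two properties.

1. $F$ is defined by inequalities with coefficients in $\{0,\pm1\}$ and integer right-hand sides.
2. All vertices of $F$ have the same positive number of ones. We call twice this number the *size* $s(F)$.

For perfect matchings, the size is the number of vertices of the graph.

**Definition.** Let $F\in\mathcal P$, let $L$ be a positive integer, and let $\alpha>0$.

- $F$ is *$L$-short* if the difference of any two of its vertices is a sum of at most $3s(F)$ integer vectors in $\operatorname{lin}F$, each of $\ell_1$-norm at most $L$.
- $F$ *$\alpha$-splits* if there are finitely many pairs $G_i,H_i\in\mathcal P$ such that
$$\operatorname{vert}F=\bigcup_i(\operatorname{vert}G_i+\operatorname{vert}H_i),\qquad s(G_i)\le \frac{s(F)}2,\qquad\sum_ie^{-\alpha s(G_i)}\le1.$$

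In a splitting, $s(G_i)+s(H_i)=s(F)$ holds automatically.

**Proposition 4.** Suppose every member of an admissible family $\mathcal P$ is $L$-short or $\alpha$-splits. Then every $P\in\mathcal P$ of size $n$ satisfies
$$\sigma_2(P)\le m^{O(L)}\,e^{\alpha n},\qquad\sigma_d(P)\le m^{O(dL)}\,e^{\alpha n\log_2n}.$$

The rest of this section proves the proposition.

### Classes of weights

Put
$$\mathcal S=\{a\in\mathbb Z^E:\|a\|_1\le L\},\qquad Q=3n(m+1)L+1.$$
Two vectors $w\in\mathbb R^E$ belong to the same *class* if they give the same sign ($+$, $-$ or $0$) to each of the linear forms
$$Q\,w(a)-j\,w(b),\qquad a,b\in\mathcal S,\quad j\in\mathbb Z,\quad|j|\le Q.\tag{1}$$
Classes are invariant under positive scaling. Since $|\mathcal S|\le(2m+1)^L$ and $n\le2m$, the number of forms is $N=m^{O(L)}$.

For a class $C$, let $U(F,C)$ be the set of vertices of $F$ that are the unique minimizer over $F$ of some $w\in C$.

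**Lemma 5 (leading-order reduction).** Let $F\in\mathcal P$ be $L$-short, with $s(F)\le n$ and $\dim F\ge1$. For every class $C$, the set $U(F,C)$ is empty or lies in a proper face of $F$.

*Proof.* Fix $w\in C$, and choose $b$ maximizing $w$ over the centrally symmetric set $\mathcal S_F=\mathcal S\cap\operatorname{lin}F$.

Suppose $w(b)=0$. Then $w$ vanishes on $\mathcal S_F$, and by (1) with $j=0$ so does every member of $C$. Since $F$ is short, every member of $C$ is constant on $F$. Hence $U(F,C)$ is empty.

Otherwise every $w'\in C$ has $w'(b)>0$, and we rescale so that $w(b)=w'(b)=1$. For $a\in\mathcal S_F$ we have $|w(a)|\le1$, so $j/Q\le w(a)\le(j+1)/Q$ for some integer $j$ with $-Q\le j<Q$. By (1), the same inequalities hold for $w'(a)$. Thus $|w(a)-w'(a)|\le1/Q$, and shortness gives
$$|(w-w')(x-y)|\le 3n/Q\qquad\text{for all }x,y\in\operatorname{vert}F.$$
Let $\mu=\min_Fw$. Taking $x$ to minimize $w'$ and $y$ to minimize $w$, we obtain
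$$w(x)\le\mu+3n/Q\qquad\text{for all }x\in U(F,C).\tag{2}$$

Suppose $U(F,C)$ is nonempty and lies in no proper face. Choose points of $U(F,C)$ one at a time, each outside the smallest face containing the earlier ones. This yields $k\le m+1$ points that lie in no common proper face. Let $z$ be their average.

Consider a defining inequality of $F$. If it is tight at $z$, then it is tight at all $k$ points, hence on all of $F$, so moving along $b$ preserves it. If it is not tight at $z$, its slack there is at least $1/k$ by integrality, and its linear part has absolute value at most $L$ on $b$. Therefore $z-b/(kL)\in F$. By (2),
$$\mu\le w(z)-\frac1{kL}\le\mu+\frac{3n}Q-\frac1{(m+1)L}<\mu,$$
a contradiction. ∎

For a finite set $\mathcal X\subset\mathbb R^E$, put $v(\mathcal X)=\sigma_2(\operatorname{conv}\mathcal X)$, with $v(\emptyset)=0$. Then
$$v(\mathcal X\cup\mathcal Y)\le v(\mathcal X)+v(\mathcal Y),\qquad v(\mathcal X+\mathcal Y)\le v(\mathcal X)+v(\mathcal Y).\tag{3}$$
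The second inequality holds because every outer edge normal of a Minkowski sum of polygons is an outer edge normal of a summand.

**Lemma 6.** For every class $C$ and every $F\in\mathcal P$ of size $s\le n$, there is a set $\mathcal X(F,C)$ such that
$$U(F,C)\subseteq\mathcal X(F,C)\subseteq\operatorname{vert}F,\qquad v(\mathcal X(F,C))\le se^{\alpha s},\qquad|\mathcal X(F,C)|\le e^{\alpha s\log_2s}.$$

*Proof.* We use induction on $s$ and, for fixed $s$, on $\dim F$. If $F$ is a point or $U(F,C)$ is empty, take $\mathcal X(F,C)=U(F,C)$.

Otherwise, suppose first that $F$ is short. Lemma 5 gives a proper face $F'$ containing $U(F,C)$. Then $U(F,C)\subseteq U(F',C)$, and we take $\mathcal X(F,C)=\mathcal X(F',C)$.

In the remaining case $F$ splits, and we take
$$\mathcal X(F,C)=\bigcup_i\big(\mathcal X(G_i,C)+\mathcal X(H_i,C)\big).$$
Suppose $g+h$, with $g\in\operatorname{vert}G_i$ and $h\in\operatorname{vert}H_i$, uniquely minimizes $w$ over $F$. Then $g$ and $h$ uniquely minimize $w$ over $G_i$ and $H_i$. So $\mathcal X(F,C)$ contains $U(F,C)$.

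Write $a_i=s(G_i)\le s/2$. By (3) and induction,
$$v(\mathcal X(F,C))\le\sum_i\Big(a_ie^{\alpha a_i}+(s-a_i)e^{\alpha(s-a_i)}\Big)\le se^{\alpha s}\sum_ie^{-\alpha a_i}\le se^{\alpha s}.$$
Also $a_i\log_2a_i+(s-a_i)\log_2(s-a_i)\le s\log_2s-a_i$. Therefore
$$|\mathcal X(F,C)|\le e^{\alpha s\log_2s}\sum_ie^{-\alpha a_i}\le e^{\alpha s\log_2s}.\qquad∎$$

*Proof of Proposition 4.* Let $\pi:\mathbb R^E\to\mathbb R^d$ be linear. Fix a vector $w_0$ taking distinct values on the vertices of $P$, and put $W=\operatorname{im}\pi^{\mathsf T}+\mathbb Rw_0$. Since $\dim W\le d+1$, the standard bound on the faces of a hyperplane arrangement shows that the number of classes meeting $W$ is at most
$$\sum_{i\le d+1}2^i\binom Ni\le(2N+1)^{d+1}=m^{O(dL)}.$$

Let $p$ be a vertex of $\pi(P)$, and let $y$ be a linear functional minimized on $\pi(P)$ only at $p$. For small $\varepsilon>0$, the vector $\pi^{\mathsf T}y+\varepsilon w_0\in W$ has a unique minimizer over $P$, and this minimizer maps to $p$.

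Thus $p\in\pi(\mathcal X(P,C))$ for some class $C$ meeting $W$. Since $p$ is a vertex of $\pi(P)$, it is also a vertex of $\operatorname{conv}\pi(\mathcal X(P,C))$. Summing the bounds of Lemma 6 over these classes proves both claims; the factor $n\le2m$ is absorbed into $m^{O(L)}$. ∎

## 3. Perfect matchings

Let $n\ge4$ be even, and let $E$ be the edge set of $K_n$. For a nonempty set $V\subseteq[n]$ of even size, let $\mathrm{PM}(V)\subset\mathbb R^E$ be the convex hull of the perfect matchings of $V$. For $S\subseteq V$, let $\delta(S)$ be the set of edges between $S$ and $V\setminus S$.

We use two published facts.

**Edmonds' theorem [E1].** $\mathrm{PM}(V)$ consists of the nonnegative vectors $x$ supported on edges inside $V$ such that $x(\delta(v))=1$ for all $v\in V$ and $x(\delta(S))\ge1$ for all $S\subset V$ of odd size.

It follows that the nonempty faces of all the polytopes $\mathrm{PM}(V)$ form an admissible family. A face of $\mathrm{PM}(V)$ has size $|V|$.

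For such a face $F$, let $E_F$ be the set of edges used by at least one matching of $F$. Call an odd set $S\subset V$ *tight* if every matching of $F$ has exactly one edge in $\delta(S)$.

**Uncrossing ([ELP]; see also [ST, §2]).** There is a laminar family $\mathcal L$ of tight sets, containing all singletons, such that
$$\operatorname{lin}F=\{z:\operatorname{supp}z\subseteq E_F,\ z(\delta(T))=0\text{ for all }T\in\mathcal L\}.\tag{4}$$
Here *laminar* means that any two members are nested or disjoint.

For the rest of this section, fix $0<\alpha\le1$ and put
$$\ell=\lceil\ln(2n)/\alpha\rceil.$$

### Region growing

The following lemma discounts large boundary nodes exponentially. This discount is what gives general graphs the same bound as bipartite graphs.

**Lemma 7.** Let $\Gamma$ be a graph whose nodes $S$ have integer sizes $1\le|S|\le\ell$, with total size $s\le n$. Write $\operatorname{vol}X$ for the total size of a set $X$ of nodes. At least one of the following holds.

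(a) Any two nodes are joined by a path whose nodes have total size at most $6\ell$.

(b) There is a nonempty set $X$ of nodes whose set $Y$ of neighbours outside $X$ satisfies
$$\operatorname{vol}(X\cup Y)\le s/2,\qquad\sum_{S\in Y}e^{-\alpha|S|}\le\alpha\operatorname{vol}X.$$

*Proof.* For nodes $R$ and $S$, let $b_R(S)$ be the least total size of the nodes other than $R$ on a path from $R$ to $S$. Put $b_R(S)=\infty$ if there is no such path. Call $\{S:b_R(S)\le2\ell\}$ the *ball* of $R$.

If every ball has volume greater than $s/2$, then any two balls intersect, and (a) follows.

Otherwise fix a node $R$ whose ball has volume at most $s/2$, and write $b=b_R$. For an integer $j\ge0$, let $X_j=\{S:b(S)\le j\}$, and let $Y_j$ be the set of its neighbours outside $X_j$. Put
$$x_j=\operatorname{vol}X_j,\qquad y_j=\sum_{S\in Y_j}e^{-\alpha|S|},\qquad Z=\sum_S|S|e^{-\alpha b(S)}.$$

If $S\in Y_j$, then $S\ne R$ and $b(S)-|S|\le j<b(S)$. So each $S$ lies in $Y_j$ for at most $|S|$ values of $j$, and for each of them $e^{-\alpha j}e^{-\alpha|S|}\le e^{-\alpha b(S)}$. Hence
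$$\sum_{j\ge0}e^{-\alpha j}y_j\le Z-|R|\le Z-1.$$
On the other hand,
$$\sum_{j\ge0}e^{-\alpha j}\alpha x_j=\frac{\alpha Z}{1-e^{-\alpha}}\ge Z.$$
Thus $\sum_{j\ge0}e^{-\alpha j}(\alpha x_j-y_j)\ge1$. The terms with $j\ge\ell$ contribute at most
$$\frac{\alpha ne^{-\alpha\ell}}{1-e^{-\alpha}}\le2ne^{-\alpha\ell}\le1.$$
So $y_j\le\alpha x_j$ for some $j<\ell$. For this $j$, the set $X_j\cup Y_j$ lies in the ball of $R$, which proves (b). ∎

### Every face is short or splits

**Proposition 8.** Every nonempty face $F$ of $\mathrm{PM}(V)$ is $26\ell$-short or $\alpha$-splits.

*Proof.* Put $s=|V|$. If $s\le2\ell$, the difference of two matchings already has norm at most $2\ell$, so $F$ is short. Assume from now on that $s>2\ell$.

**Step 1: a criterion for splitting.** Suppose $\mathcal A$ is a family of nonempty subsets of $V$, each of size at most $s/2$, such that

- every matching of $F$ avoids $\delta(A)$ for some $A\in\mathcal A$, and
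- $\sum_{A\in\mathcal A}e^{-\alpha|A|}\le1$.

Then $F$ $\alpha$-splits. Indeed, $F\cap\{x:x(\delta(A))=0\}$, if nonempty, is a face of $\mathrm{PM}(A)\times\mathrm{PM}(V\setminus A)$. It is therefore the product of a face of $\mathrm{PM}(A)$, which has size $|A|$, and a face of $\mathrm{PM}(V\setminus A)$.

**Step 2: large tight sets.** Suppose some tight set $S$ has $\ell<|S|\le s/2$. In each matching of $F$, exactly one vertex $v\in S$ is matched outside $S$, so that matching avoids $\delta(S\setminus\{v\})$. The family $\{S\setminus\{v\}:v\in S\}$ satisfies Step 1, because $ne^{-\alpha\ell}\le1$.

We may therefore assume that there is no such set. Complements of tight sets are tight, so every tight set or its complement has at most $\ell$ elements.

**Step 3: contraction.** Replace members of $\mathcal L$ by their complements where necessary, so that all have at most $\ell$ elements. This preserves (4).

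The family also remains laminar. For any two members $S,T$, one of the four sets
$$S\cap T,\qquad S\setminus T,\qquad T\setminus S,\qquad V\setminus(S\cup T)$$
is empty, since this property is invariant under complementation. The last set is nonempty because $s>2\ell$.

Call the maximal members of $\mathcal L$ *blocks*. They partition $V$. Let $\Gamma$ be the multigraph whose nodes are the blocks and whose edges are the edges of $E_F$ joining different blocks. Since blocks are tight, every matching $M$ of $F$ induces a perfect matching $M_\Gamma$ of $\Gamma$. We apply Lemma 7 to $\Gamma$, taking the size of a block to be its cardinality.

**Step 4: in case (b), $F$ splits.** For $J\subseteq Y$, let $A_J$ be the union of the blocks in $X\cup J$. Then $1\le|A_J|\le s/2$.

Given a matching $M$ of $F$, let $J$ be the set of blocks of $Y$ that $M_\Gamma$ matches into $X$. Then $M$ avoids $\delta(A_J)$. Moreover,
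$$\sum_{J\subseteq Y}e^{-\alpha|A_J|}=e^{-\alpha\operatorname{vol}X}\prod_{S\in Y}\big(1+e^{-\alpha|S|}\big)\le\exp\Big(-\alpha\operatorname{vol}X+\sum_{S\in Y}e^{-\alpha|S|}\Big)\le1.$$
So Step 1 applies.

**Step 5: in case (a), $F$ is short.** Write $M[S]$ for the set of edges of a matching $M$ that lie inside a block $S$. For each edge $e$ of $\Gamma$, joining blocks $S$ and $S'$, fix a matching $M_e$ of $F$ containing $e$. Put
$$\hat e=\mathbf 1_e+M_e[S]+M_e[S'].$$
Then $\|\hat e\|_1=(|S|+|S'|)/2\le\ell$. For $T\in\mathcal L$, we have $\hat e(\delta(T))=1$ if $T\subseteq S$ or $T\subseteq S'$, and $\hat e(\delta(T))=0$ otherwise.

For a combination $\sum_e\lambda_e\hat e$, define its *degree* at a block to be the sum of the $\lambda_e$ over the edges of $\Gamma$ incident with that block. By (4), a combination whose degrees all vanish lies in $\operatorname{lin}F$.

Let $M$ be a matching of $F$. For a block $S$, let $e$ be the edge of $M$ leaving $S$, and put $u_{M,S}=M[S]-M_e[S]$. This vector has norm at most $\ell$. It lies in $\operatorname{lin}F$ by (4): for $T\in\mathcal L$ inside $S$, both terms take the value $1-\mathbf 1_e(\delta(T))$ on $\delta(T)$, and for every other $T\in\mathcal L$ both take the value $0$. By construction,
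$$M=\sum_{e\in M_\Gamma}\hat e+\sum_Su_{M,S}.\tag{5}$$

Fix a root block $R$ and put $p_R=0$. For each block $S\ne R$, choose a path $e_1,\dots,e_k$ from $R$ to $S$ as in (a), and put
$$p_S=\hat e_k-\hat e_{k-1}+\dots+(-1)^{k-1}\hat e_1.$$
This vector has norm at most $6\ell$. Its degree is $1$ at $S$, $\pm1$ at $R$, and $0$ elsewhere.

For an edge $e$ of $\Gamma$ joining $S$ and $S'$, put $q_e=\hat e-p_S-p_{S'}$. Then $\|q_e\|_1\le13\ell$. The degree of $q_e$ vanishes away from $R$, and its degree $c_e$ at $R$ lies in $\{0,\pm2\}$. Since $M_\Gamma$ covers every block exactly once,
$$\sum_{e\in M_\Gamma}q_e=\sum_{e\in M_\Gamma}\hat e-\sum_Sp_S.\tag{6}$$
Taking degrees at $R$ shows that $\sum_{e\in M_\Gamma}c_e$ does not depend on $M$.

If all $c_e$ vanish, put $q'_e=q_e$. Otherwise fix an edge $f$ with $c_f\ne0$, and put $q'_e=q_e-(c_e/c_f)q_f$. In both cases $q'_e$ is an integer vector of norm at most $26\ell$ whose degrees all vanish, so $q'_e\in\operatorname{lin}F$.

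For any two matchings $M,M'$ of $F$, equations (5) and (6) now give
$$M-M'=\sum_{e\in M_\Gamma}q'_e-\sum_{e\in M'_\Gamma}q'_e+\sum_Su_{M,S}-\sum_Su_{M',S}.$$
The right side has at most $3s$ terms. Hence $F$ is $26\ell$-short. ∎

### Proofs of Theorems 1 and 2

Apply Propositions 4 and 8 with $m=\binom n2$ and $L=26\ell=O(\alpha^{-1}\log n)$. For every $0<\alpha\le1$ we obtain
$$\ln\sigma_2(\mathrm{PM}_n)\le O(\alpha^{-1}\log^2n)+\alpha n,$$
$$\ln\sigma_d(\mathrm{PM}_n)\le O(d\alpha^{-1}\log^2n)+\alpha n\log_2n.$$

For Theorem 1, take $\alpha=(\ln n)/\sqrt n$. The propositions apply to every face of a perfect matching polytope, so the bound also holds for $B_n$.

For Theorem 2, take $\alpha=\sqrt{(d\ln n)/n}$ if this is at most $1$. Otherwise the claim follows from the trivial bound $n^n$ on the number of perfect matchings. ∎

## 4. Matroid intersection

Write $B(N)$ for the base polytope of a matroid $N$. We use three standard facts.

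- The convex hull of the common bases of $N_1$ and $N_2$ is $B(N_1)\cap B(N_2)$. It is defined by nonnegativity and the rank constraints [E2].
- Every nonempty face of a matroid base polytope is a matroid base polytope [FS, §2].
- $\operatorname{lin}B(N)$ consists of the vectors that sum to zero on each connected component of $N$ [FS, §2].

*Proof of Theorem 3.* Let $\mathcal P$ consist of the nonempty common base polytopes of pairs of matroids on $E$ with rank between $1$ and $r$.

Let $F$ be a nonempty face of a member of $\mathcal P$, and let $z$ be a point in its relative interior. Replace each of the two base polytopes by its smallest face containing $z$. This gives matroids $N_1,N_2$ such that $z$ lies in the relative interior of both $B(N_1)$ and $B(N_2)$. Consequently
$$F=B(N_1)\cap B(N_2),\qquad\operatorname{lin}F=\operatorname{lin}B(N_1)\cap\operatorname{lin}B(N_2).$$
In particular, $\mathcal P$ is admissible. The two matroids have the same loops, namely the elements $e$ with $z_e=0$.

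Following [GT], form a bipartite multigraph $\Gamma$. Its nodes are the non-loop components of $N_1$ and of $N_2$, and each non-loop element is an edge joining its two components. Give each node a size equal to its rank. The total size is then $s=s(F)$, and in every common base each node has degree equal to its size. The space $\operatorname{lin}F$ consists of the vectors on the edges of $\Gamma$ that sum to zero at every node.

Put
$$\eta=\sqrt{\frac{\ln r}r},\qquad k=\Big\lceil\frac{\ln(2r)}{\ln(1+\eta)}\Big\rceil,\qquad\alpha=\eta\ln(m+1).$$
We show that $F$ is $(4k+1)$-short or $\alpha$-splits.

**Case 1: any two nodes are joined by a path with at most $2k$ edges.** The fundamental cycles of a breadth-first spanning tree have at most $4k+1$ edges. Given alternating signs, they lie in $\operatorname{lin}F$. The difference of two common bases is a signed sum of the fundamental cycles of the non-tree edges in its support, and there are at most $s$ such edges. So $F$ is $(4k+1)$-short.

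**Case 2: some two nodes are not joined by such a path.** Their balls of radius $k$, measured in edges, are disjoint. One of them therefore has volume at most $s/2$. Since $(1+\eta)^k\ge s$, some concentric ball $X$ of radius less than $k$ has a set $Y$ of outside neighbours with
$$\operatorname{vol}Y\le\eta\operatorname{vol}X,\qquad\operatorname{vol}(X\cup Y)\le s/2.$$

A common base uses at most $\operatorname{vol}Y$ edges between $X$ and $Y$. The set $J$ of these edges thus has at most $(m+1)^{\operatorname{vol}Y}\le e^{\alpha\operatorname{vol}X}$ possible values.

Fix a value $J$ that occurs. The corresponding common bases are the sets $I\cup J\cup O$, where $I$ consists of edges inside $X$ and $O$ consists of edges with no end in $X$. The constraints at nodes of $X$ involve only $I\cup J$, and the other constraints involve only $J\cup O$. So $I$ and $O$ can be chosen independently.

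Let $G_J$ be the convex hull of the possible sets $I\cup J$, and $H_J$ that of the possible sets $O$. Counting degrees in $X$ gives $2|I|+|J|=\operatorname{vol}X$. Hence
$$\operatorname{vol}X\le s(G_J)=\operatorname{vol}X+|J|\le s/2.$$
Both $G_J$ and $H_J$ belong to $\mathcal P$: each arises from a face of $F$ by contracting elements common to all its vertices and restoring them as loops. Finally, $\sum_Je^{-\alpha s(G_J)}\le1$. So $F$ $\alpha$-splits.

Proposition 4 now gives
$$\sigma_2(P)\le m^{O(k)}(m+1)^{2\eta r}=m^{O(\sqrt{r\log r})}.\qquad∎$$

## 5. Eigenvalues and Newton polygons

In the setting of [ABG], Theorem 1 gives bounds that do not depend on the degree.

**Corollary 9.**

(i) A regular $n\times n$ min-plus matrix polynomial with at most $t$ monomials per entry has at most $t\,n^{O(\sqrt n)}$ distinct finite tropical eigenvalues.

(ii) Consider an $n\times n$ matrix of bivariate polynomials with at most $t$ monomials per entry and generic coefficients. The Newton polygon of its determinant has at most $t\,n^{O(\sqrt n)}$ vertices.

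*Proof.* (i) The finite tropical eigenvalues are the breakpoints of the optimal assignment value of the matrix evaluated at $y\in\mathbb R$ [ABG, §§2, 8]. The breakpoints of the entries divide $\mathbb R$ into at most $n^2t$ intervals. On each interval all finite entries are affine in $y$, so Theorem 1 applies to the face of $B_n$ that they define.

(ii) Generic coefficients cause no cancellation. The support function of the Newton polygon is therefore the optimal assignment value of the matrix of support functions of the entries. These functions are simultaneously linear on each of $O(n^2t)$ sectors of the plane. The vertices exposed within one sector are vertices of a single planar image of a face of $B_n$. Apply Theorem 1. ∎

By [ABG, Theorem 8.3], the bound in (i) also applies over the Puiseux series. For a regular matrix polynomial with at most $t$ monomials per entry and generic leading coefficients, it bounds the number of distinct valuations of the finite nonzero eigenvalues.
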